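\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}

\title{Freiman's $3k-4$ theorem for dense difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By studying linear systems on finite sets of points with full symmetric monodromy we prove the $3k-4$ conjecture for difference sets in every compact connected abelian group, in the whole conjectured range, and deduce its asymptotic form modulo large primes.
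\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A set of $k$ integers with at most $3k-4$ sums, or at most $3k-4$ differences, occupies more than half of an arithmetic progression. This is a classical theorem of Freiman \cite{Fre73}.

In $\Z/p$ and in the circle $\T=\R/\Z$ the sumset can wrap around, and the corresponding problem is much harder. The expected statement for the circle originates in work of Bilu \cite[Conj.~1.2]{Bil98}. We give it in the form discussed in \cite[\S1]{CdR19}, writing $\mu$ for inner Haar measure.

\begin{conj}
Let $A,B\subset\T$ satisfy $\mu(A+B)=\mu(A)+\mu(B)+\rho$ with
\[0\leq\rho<\min\{\mu(A),\,\mu(B),\,1-\mu(A+B)\}.\]
Then for some integer $n\geq1$ the dilates $n\cdot A$ and $n\cdot B$ lie in closed arcs of lengths $\mu(A)+\rho$ and $\mu(B)+\rho$, and $n\cdot(A+B)$ contains an open arc of length $\mu(A)+\mu(B)$.
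\end{conj}

Candela and de Roton \cite{CdR19} proved this when $\rho$ is below a very small absolute constant, and for $A=B$ up to doubling $2+10^{-4}$. For a qualitative stability theorem in compact connected abelian groups see \cite{Tao18}.

Modulo a prime, the published results give up either on the density or on the doubling. Doubling $3$ is reached for extremely sparse sets \cite{BLR98,GR06}. At the conjectured density, Grynkiewicz \cite{Gry24} covers $|A\pm A|\leq 2.01|A|-3$, improving on \cite{SZ09}. In between, Lev and Shkredov \cite{LSh20} treat difference sets with $|A-A|<2.6|A|-3$ and $|A|<0.0045p$; for sums see also \cite{LSe23} and the survey in \cite[\S1]{Gry24}.

Here we settle the case of difference sets, and we do so in any compact connected abelian group.

\begin{thmA}
Let $G$ be a compact connected abelian group and let $A\subset G$ have inner measure $\alpha>0$. If
\begin{equation}\label{eq: hyp}
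\mu(A-A)<\min\{3\alpha,\ \tfrac12+\alpha,\ 1\},
\end{equation}
then there are a non-zero character $\chi\colon G\to\T$ and a closed arc $I$ of length $\mu(A-A)-\alpha$ such that
\[A\subset\chi^{-1}(I)\quad\text{and}\quad\chi^{-1}\big((-\alpha,\alpha)\big)\subset A-A.\]

In particular, the Conjecture is true for $B=-A$.
\end{thmA}

Neither the constant $3$ nor the length of $I$ can be improved (Remark \ref{rem: sharp}). A limiting argument gives the following consequence.

\begin{thmB}
Let $\epsilon>0$ and let $p$ be a prime which is sufficiently large in terms of $\epsilon$. If $A\subset\Z/p$ satisfies $|A|\leq p/2$ and
\[|A-A|\leq\min\{3|A|-4,\ (3-\epsilon)|A|,\ |A|+(\tfrac12-\epsilon)p\},\]
then $A$ lies in an arithmetic progression with at most $|A-A|-|A|+1$ terms, and $A-A$ contains a progression with the same difference and $2|A|-1$ terms.
\end{thmB}

Thus, for large primes, the constants $2.6$ and $0.0045$ of \cite{LSh20} can be replaced simultaneously by $3-\epsilon$ and $1/4$.

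Our approach is algebraic. We replace two subsets of the circle by spaces $U$, $V$ of polynomials and restrict these to the roots of $X^N-X-t$. The trinomial imitates the relation $X^N=1$ at a negligible cost, but its Galois group is the full symmetric group. We then cut with a section of $U$ through many of the roots. This shows that if $UV$ is small, then the quadrics containing the point set defined by $U$ have a common tangent direction. Such a direction yields a Freiman homomorphism to $\R$, which unwraps the set.

The point is that the hypothesis concerns $UV$ while the conclusion concerns $U^2$, on which we make no assumption. This is what difference sets require, because $A-A$ and $A+A$ are governed by the same additive quadruples. For general $B$ we obtain a homomorphism on one summand only (Theorem \ref{thm: rectification}), so we do not prove the Conjecture for arbitrary pairs.

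The use of monodromy and of hyperplanes through many points comes from Castelnuovo theory \cite{Har82,Pet08}. The central estimate adapts Petridis' proof of Pl\"unnecke's inequality \cite{Pet12}, linearised in \cite{Lec14}, to a multiplication that is only partially defined. A different algebraic form of Freiman's theorem, for function fields, is proved in \cite{CZ24}.

\section{Notations and conventions}
\begin{itemize}
\item Compact groups are Hausdorff and are written additively. A character is a continuous homomorphism to $\T$, and $\|s\|$ is the distance from $s\in\T$ to $0$.
\item The inner measure of a set is the supremum of the normalised Haar measures of its compact subsets.
\item A subset of $\T^d$ is \emph{simple} if it is a finite union of products of open arcs.
\item A map $\varphi\colon A\to\R$ is a \emph{Freiman homomorphism} if $a_1+a_2=a_3+a_4$ implies $\varphi(a_1)+\varphi(a_2)=\varphi(a_3)+\varphi(a_4)$. Equivalently, $\varphi(a)-\varphi(b)$ depends only on $a-b$.
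\item For subspaces $U,V$ of a commutative algebra, $UV$ is the span of all products $uv$, and $U^2=UU$.
\end{itemize}

\subsection{Sumsets}
We will use three known results.

\begin{thm}[{\cite[Satz~1]{Kne56}}]\label{thm: Kneser}
Let $X,Y$ be non-empty compact subsets of a compact abelian group with Haar measure $\nu$. If $\nu(X+Y)<\nu(X)+\nu(Y)$, then the stabiliser $P$ of $X+Y$ is open and
\[\nu(X+Y)=\nu(X+P)+\nu(Y+P)-\nu(P).\]
In particular, $\mu(X+Y)\geq\min\{1,\mu(X)+\mu(Y)\}$ in $\T$.
\end{thm}

\begin{thm}[{\cite{Fre73,LSm95,BG10}, see \cite[Thm.~1.1]{Gry24}}]\label{thm: integers}
Let $A\subset\Z$ be finite with $|A-A|\leq3|A|-4$ and let $d=\gcd(A-A)$. Then $A$ lies in a progression of difference $d$ with at most $|A-A|-|A|+1$ terms, and $A-A$ contains a progression of difference $d$ with $2|A|-1$ terms.
\end{thm}

In this situation all differences have absolute value at most $(2|A|-4)d$, so the second progression contains $0$. As $A-A$ is symmetric, it therefore contains $jd$ whenever $|j|<|A|$.

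\begin{thm}[{\cite{BLR98,GR06}}]\label{thm: sparse}
There is a constant $c_0>0$ such that, for $p$ prime, every $A\subset\Z/p$ with $|A-A|\leq3|A|$ and $|A|\leq c_0p$ lies in a progression with at most $(p+1)/2$ terms.
\end{thm}

The version for sums suffices here, since $|A+A|\leq9|A|$ by Pl\"unnecke's inequality.

\section{Linear systems on points in symmetric position}
Let $E$ be the splitting field of a separable polynomial of degree $N$ in characteristic zero and let $\Gamma\subset E$ be the set of its roots. Throughout this section we assume that the Galois group is the full symmetric group of $\Gamma$.

Let $R=E^\Gamma$ be the algebra of functions on $\Gamma$, with the pairing $\langle f,h\rangle=\sum_\Gamma fh$. The Galois group acts on $R$ by the semi-linear ring automorphisms given by $(\sigma f)(\sigma\gamma)=\sigma(f(\gamma))$, and this action preserves orthogonality. For an $E$-subspace $X\subset R$ and $S\subset\Gamma$ we denote by $X|_S$ the image and by $X(-S)$ the kernel of the restriction $X\to E^S$.

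We call $X$ \emph{symmetric} if it is stable under the Galois group, and \emph{$S$-symmetric} if it is stable under the stabiliser of the set $S$.

\begin{lem}\label{lem: uniform}
If $X$ is $S$-symmetric, then $X|_{S'}=E^{S'}$ for every $S'\subset S$ with $|S'|\leq\dim X|_S$. If $X$ is symmetric, then $\dim X|_S=\min\{\dim X,|S|\}$ for every $S$.
\end{lem}
\begin{proof}
Some subset of $S$ of cardinality $|S'|$ imposes independent conditions on $X$, and it is conjugate to $S'$ under the stabiliser of $S$. The second claim follows from the first, applied to $\Gamma$.
\end{proof}

Next we show that a multiplication map is surjective as soon as a few sections are left over.

\begin{lem}\label{lem: multiplication}
Let $U$ be symmetric, $\gamma_0\in\Gamma$ and $X=U(-\gamma_0)$. Let $k\geq1$ satisfy $\binom{k+2}2>N$ and let $S\subset\Gamma\setminus\{\gamma_0\}$ have $\dim X-k$ elements. Then
\[X^2(-S)=X(-S)\cdot X.\]
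\end{lem}
\begin{proof}
Put $s=|S|$ and extend $S=\{\gamma_1,\dots,\gamma_s\}$ to distinct points $\gamma_1,\dots,\gamma_{s+k}$ different from $\gamma_0$. By Lemma \ref{lem: uniform} there is a basis $x_1,\dots,x_{s+k}$ of $X$ with $x_i(\gamma_j)=\delta_{ij}$. The Galois group induces every permutation of this basis.

The space $X^2(-S)$ is spanned by $X(-S)\cdot X$ and the products $x_ix_j$ with $i<j\leq s$. If the claim fails, we may therefore assume that $x_{s-1}x_s\notin\sum_{a>s}x_aX$. Permuting the basis we find, for all $s-1\leq i<j\leq s+k$,
\[x_ix_j\notin\sum_{a\geq s-1,\ a\neq i,j}x_aX.\]
The right hand side contains all other products $x_{i'}x_{j'}$ with $s-1\leq i'<j'\leq s+k$. Thus we have $\binom{k+2}2$ linearly independent elements of $R$, a contradiction.
\end{proof}

We can now state the main algebraic result. Its conclusion means that the intersection of the quadrics containing the image of $\Gamma$ in $\mathbb P(U^\vee)$ has a non-zero tangent vector at $\gamma_0$.

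\begin{thm}\label{thm: tangent}
Let $U,V\subset R$ be symmetric subspaces of dimensions $n_1,n_2$ and let $r\geq0$ be an integer with $\dim UV\leq n_1+n_2+r$. Choose $k\geq1$ with $\binom{k+2}2>N$ and put
\[n_3=N-n_1-n_2-r,\qquad m=n_1-k.\]
If
\begin{equation}\label{eq: numerical}
\min\{m,n_2\}+\min\{m,n_3\}>m+r+k,
\end{equation}
then $U(-\gamma_0)^2\neq U^2(-\gamma_0)$ for every $\gamma_0\in\Gamma$.
\end{thm}

The proof occupies the rest of this section. Fix a set $Z\subset\Gamma$ of $m$ points containing $\gamma_0$ and put $W=(UV)^\perp$, a symmetric subspace of dimension at least $n_3$. By \eqref{eq: numerical} each of $m,n_2,n_3$ exceeds $r+k$, so Lemma \ref{lem: uniform} gives
\begin{equation}\label{eq: ranks}
U|_Z=E^Z,\qquad\dim V|_Z>r+k,\qquad\dim W|_Z>r+k.
\end{equation}

By Galois descent $U(-Z)$ has a basis $x=u_1,u_2,\dots,u_k$ of vectors fixed by the stabiliser of $Z$. Being fixed and non-zero, $x$ vanishes nowhere on $\Gamma\setminus Z$. Since $n_2\leq N-m$, it follows that $\dim xV=n_2$.

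For a subspace $Y\subset V$ we set
\[M_Y=UY+xV,\qquad e(Y)=\dim M_Y(-Z)/xV.\]
Note that $M_Y(-Z)=(UY)(-Z)+xV$, and that $e(V)=\dim UV-m-n_2\leq r+k$.

From now on let $Y$ be a $Z$-symmetric subspace of $V$ for which $e(Y)-\dim Y$ is minimal. Comparing $Y$ with $V$ and with its own $Z$-symmetric subspaces $Y'$ we get
\begin{gather}
\dim V/Y+e(Y)\leq r+k,\label{eq: cut}\\
e(Y)-e(Y')\leq\dim Y/Y'.\label{eq: minimal}
\end{gather}

For $z\in W$ and $1\leq i\leq k$ consider the linear form
\[L_i^z\colon R\to E,\qquad L_i^z(f)=\sum_{\Gamma\setminus Z}\frac{u_izf}{x}.\]
It vanishes on $xV$, because $L_i^z(xv)=\langle z,u_iv\rangle=0$. We will use the $Z$-symmetric spaces
\begin{align*}
W_j&=\{z\in W\mid L_1^z,\dots,L_j^z\text{ vanish on }M_Y(-Z)\},\\
T_j&=xV+u_2Y+\dots+u_jY\subset M_Y(-Z),\\
Y_j&=\{y\in Y\mid u_jy\in T_{j-1}\}\qquad(j\geq2).
\end{align*}
Here $W_1=W$, $T_1=xV$ and $Y/Y_j\cong T_j/T_{j-1}$. By \eqref{eq: cut} the spaces $Y$ and $Y_j$ have codimension at most $r+k$ in $V$. By \eqref{eq: ranks} and Lemma \ref{lem: uniform} none of them has a base point on $Z$. In particular $M_Y|_Z=E^Z$.

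Let $z\in W_j$ and $i\leq j$. On $M_Y$ the form $L_i^z$ factors through $M_Y|_Z=E^Z$. Hence there is a unique function $z_i\in R$ with
\[z_i=u_iz/x\ \text{ on }\Gamma\setminus Z,\qquad z_i\in M_Y^\perp.\]
By uniqueness $z_1=z$. Finally, a \emph{relation of length $j$} is a tuple $(y_1,\dots,y_j)\in V\times Y^{j-1}$ with $\sum u_iy_i=0$.

\begin{lem}\label{lem: lambda}
There are functions $\lambda_1=1,\lambda_2,\dots,\lambda_k$ on $Z$ with the following properties.
\begin{enumerate}
\item If $z\in W_j$ and $i\leq j$, then $z_i=\lambda_iz$ on $Z$.
\item If $W_j|_Z\neq0$, then every relation of length $j$ satisfies $\sum\lambda_iy_i=0$ on $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $z\in W_j$ and let $(y_1,\dots,y_j)$ be a relation. The function $\sum z_iy_i$ vanishes on $\Gamma\setminus Z$. It is orthogonal to $U$, since $z_1\in(UV)^\perp$ and $z_i\in(UY)^\perp$. As $U|_Z=E^Z$, we conclude that
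\begin{equation}\label{eq: relation}
z_1y_1+\dots+z_jy_j=0\quad\text{in }R.
\end{equation}

Fix $\gamma\in Z$. For each $j\geq2$ choose a relation of length $j$ with $y_j(\gamma)\neq0$, which is possible because $\gamma$ is not a base point of $Y_j$. Define $\lambda_j(\gamma)$ recursively by $\sum_{i\leq j}\lambda_i(\gamma)y_i(\gamma)=0$. The first item follows from \eqref{eq: relation} by induction on $i$.

If $W_j|_Z\neq0$, then by Lemma \ref{lem: uniform} there is for each $\gamma\in Z$ some $z\in W_j$ with $z(\gamma)\neq0$. The second item now follows from the first and \eqref{eq: relation}.
\end{proof}

\begin{prop}\label{prop: codimension}
We have $\dim W/W_j\leq\dim T_j/xV$ for $1\leq j\leq k$. In particular $\dim W/W_k\leq e(Y)$.
\end{prop}
\begin{proof}
The case $j=1$ is trivial. Let $j\geq2$ and assume the claim for $j-1$. The space $W_j$ is the kernel of
\[W_{j-1}\to M_Y(-Z)^\vee,\qquad z\mapsto L_j^z.\]
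We estimate the rank of this map twice; the first estimate is needed to prove the second.

For $z\in W_{j-1}$, $y\in Y$ and $i<j$ we have $L_j^z(u_iy)=L_i^z(u_jy)=0$. Thus $L_j^z$ vanishes on $T_{j-1}$ and
\[\dim W/W_j\leq\dim T_{j-1}/xV+\dim M_Y(-Z)/T_{j-1}=e(Y)\leq r+k.\]
By \eqref{eq: ranks} we have $W_j|_Z\neq0$, so Lemma \ref{lem: lambda}(2) applies to relations of length $j$.

Now let $z\in W_{j-1}$, $a\in U$ and $y\in Y_j$, and choose a relation $(y_1,\dots,y_{j-1},y)$. Using first $\langle z_i,ay_i\rangle=0$ and then both parts of Lemma \ref{lem: lambda} we compute
\[L_j^z(ay)=-\sum_{i<j}\sum_{\Gamma\setminus Z}z_iay_i
=\sum_{i<j}\sum_Zz_iay_i
=\sum_Zza\sum_{i<j}\lambda_iy_i
=-\sum_Z\lambda_jz\,ay.\]
By linearity $L_j^z(f)=-\sum_Z\lambda_jzf$ for all $f\in UY_j$. Therefore $L_j^z$ vanishes on $(UY_j)(-Z)+xV=M_{Y_j}(-Z)$, and \eqref{eq: minimal} gives
\[\dim W_{j-1}/W_j\leq e(Y)-e(Y_j)\leq\dim Y/Y_j=\dim T_j/T_{j-1}.\]
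This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: tangent}]
Assume that $U(-\gamma_0)^2=U^2(-\gamma_0)$. Lemma \ref{lem: multiplication} with $S=Z\setminus\{\gamma_0\}$ then gives
\[xU\subset U^2(-Z)=U(-Z)\cdot U(-\gamma_0).\]
Applying this to an element of $U$ with value $1$ at $\gamma_0$, we find $a_1,\dots,a_k\in U$ with
\[\sum u_ia_i=0,\qquad a_1(\gamma_0)=1,\qquad a_i(\gamma_0)=0\ \text{ for }i\geq2.\]
The function $h=\sum\lambda_ia_i$ on $Z$ has $h(\gamma_0)=1$. For $z\in W_k$ the sum $\sum z_ia_i$ vanishes off $Z$ and equals $zh$ on $Z$. So for all $y\in Y$
\begin{equation}\label{eq: final}
\sum_Zzyh=\sum_i\langle z_i,a_iy\rangle=0.
\end{equation}

On the other hand, Proposition \ref{prop: codimension}, \eqref{eq: cut} and \eqref{eq: numerical} show that
\[\dim W_k|_Z+\dim Y|_Z\geq\min\{m,n_3\}+\min\{m,n_2\}-(r+k)>m.\]
Hence we can write $Z\setminus\{\gamma_0\}=S_1\cup S_2$ with $|S_1|<\dim W_k|_Z$ and $|S_2|<\dim Y|_Z$. By Lemma \ref{lem: uniform} there are $z\in W_k(-S_1)$ and $y\in Y(-S_2)$ with $z(\gamma_0)=y(\gamma_0)=1$. For these the left hand side of \eqref{eq: final} equals $1$, a contradiction.
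\end{proof}

\section{Simple subsets of the circle with few differences}
We first translate Theorem \ref{thm: tangent} into a statement on sumsets. At this stage the second summand is arbitrary.

\begin{thm}\label{thm: rectification}
Let $A,B\subset\T\setminus\{0\}=(0,1)$ be simple sets of measures $\alpha_1,\alpha_2$ and let $\rho\geq0$ satisfy $\mu(A+B)\leq\alpha_1+\alpha_2+\rho$. Put $\alpha_3=1-\alpha_1-\alpha_2-\rho$ and assume
\[\min\{\alpha_1,\alpha_2\}+\min\{\alpha_1,\alpha_3\}>\alpha_1+\rho.\]
Then $A\subset\T$ admits a non-constant Freiman homomorphism $\varphi\colon A\to\R$, given on the connected components $I_i$ of $A$ by
\[\varphi(a)=sa+\kappa_i\qquad(a\in I_i\subset(0,1))\]
with rational numbers $s$ and $\kappa_i$.
\end{thm}
\begin{proof}
Call a tuple $(i_1,i_2,i_3,i_4,\delta)$ with $\delta\in\{0,1\}$ \emph{admissible} if there are real numbers $b_l\in I_{i_l}$ with $b_1+b_2=b_3+b_4+\delta$. A map of the stated form is a Freiman homomorphism if and only if
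\begin{equation}\label{eq: system}
\delta s+\kappa_{i_1}+\kappa_{i_2}-\kappa_{i_3}-\kappa_{i_4}=0\quad\text{for all admissible tuples.}
\end{equation}
The constant maps form a line of solutions. Since the system has integer coefficients, it is enough to find a solution outside this line over some field of characteristic zero.

Let $N$ be large. The polynomial $X^N-X$ has $N-1$ simple critical points $\xi$, with pairwise distinct critical values $(1/N-1)\xi$. Its monodromy group is therefore transitive and generated by transpositions. In other words, $X^N-X-t$ has full symmetric Galois group over $\C(t)$, and the previous section applies to it.

Let $\theta\in R$ be the inclusion $\Gamma\subset E$. It is fixed by the Galois group, $1,\theta,\dots,\theta^{N-1}$ is a basis of $R$, and $\theta^N=\theta+t$. Let $A_N$ be the set of integers $a\in(0,N)$ with $a/N\in A$, define $B_N$ likewise, and consider the symmetric subspaces
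\[U=\operatorname{span}\{\theta^a\mid a\in A_N\},\qquad V=\operatorname{span}\{\theta^b\mid b\in B_N\}.\]
Their dimensions are $\alpha_1N+O(1)$ and $\alpha_2N+O(1)$. Because $\theta^{N+j}=\theta^{j+1}+t\theta^j$, the product $UV$ lies in the span of those $\theta^j$ and $\theta^{j+1}$ for which $0\leq j<N$ and $j/N\in A+B\subset\T$. As $A+B$ is a finite union of arcs,
\[\dim UV\leq\mu(A+B)N+O(1).\]
We may thus take $r=\rho N+O(1)$ and $k=\lceil\sqrt{2N}\rceil$, and \eqref{eq: numerical} holds for large $N$.

Fix a root $\gamma_0$. By Theorem \ref{thm: tangent} there is a linear form $D$ on $U^2$ which vanishes on $U(-\gamma_0)^2$ but not on $U^2(-\gamma_0)$. Put $e_a=(\theta/\gamma_0)^a$, so that $e_a(\gamma_0)=1$, and fix $a_0\in A_N$. Expanding $D\big((e_a-e_{a_0})(e_b-e_{a_0})\big)=0$ we get
\[D(e_{a+b})=\psi(a)+\psi(b)\quad(a,b\in A_N),\qquad\text{where }\psi(a)=D(e_{a+a_0})-\tfrac12D(e_{2a_0}).\]
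The function $\psi$ is not constant, for otherwise $D$ would be a multiple of the evaluation at $\gamma_0$. From $(a+1)+b=a+(b+1)$ we see that $\psi(a+1)-\psi(a)$ takes the same value $s_0$ wherever it is defined. So there are $\kappa_i\in E$ with
\[\psi(a)=s_0a+\kappa_i\quad\text{for }a/N\in I_i.\]

Now consider one of the finitely many admissible tuples. The intervals are open and $N$ is large, so there are integers $a_l$ with $a_l/N\in I_{i_l}$, with $(a_3+1)/N\in I_{i_3}$, and with $a_1+a_2=a_3+a_4+\delta N$. Setting $\tau=\gamma_0^{1-N}$, the equation of $\theta$ reads $e_N=\tau e_1+(1-\tau)e_0$. For both values of $\delta$ we thus have
\[e_{a_1+a_2}=e_{a_3+a_4}+\delta\tau\,(e_{a_3+a_4+1}-e_{a_3+a_4}).\]
Applying $D$ gives
\[\delta Ns_0+\kappa_{i_1}+\kappa_{i_2}-\kappa_{i_3}-\kappa_{i_4}=\delta\tau s_0.\]
Hence $s=(N-\tau)s_0$ and the $\kappa_i$ solve \eqref{eq: system}. Finally $\tau\neq N$, because $\gamma_0$ is a simple root. So if $s=0$ then $s_0=0$, and then the $\kappa_i$ are not all equal.
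\end{proof}

In the rest of this section we prove the covering statement of Theorem A for simple subsets of the circle.

\begin{prop}\label{prop: circle}
Let $A\subset\T$ be a simple set of measure $\alpha>0$ satisfying \eqref{eq: hyp}. Then for some integer $q\geq1$ the dilate $q\cdot A$ lies in a closed arc of length $\mu(A-A)-\alpha$.
\end{prop}

After a translation we may assume $0\notin A$. The number $\rho=\mu(A-A)-2\alpha$ is non-negative by Theorem \ref{thm: Kneser}, and \eqref{eq: hyp} says that $\rho<\min\{\alpha,1-\mu(A-A)\}$. So Theorem \ref{thm: rectification} applies with $B=-A$. Let $\varphi$ be the resulting homomorphism and $s$ its slope.

\subsection{The case $s=0$}
We show that this case does not occur. Let $A_1,\dots,A_h$ be the level sets of $\varphi$, ordered by increasing value. We have $h\geq2$. Write $\beta_i=\mu(A_i)$ and choose $l$ with $\beta_l$ maximal. Along the sequence of pairs
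\[(i,j)=(1,h),(1,h-1),\dots,(1,l),(2,l),\dots,(h,l),(h,l-1),\dots,(h,1)\]
the number $\varphi(A_i)-\varphi(A_j)$ increases strictly, so the corresponding sets $A_i-A_j$ are pairwise disjoint. Since $\mu(A-A)<1$, each has measure at least $\beta_i+\beta_j$ by Theorem \ref{thm: Kneser}. Adding up we get
\begin{align*}
\mu(A-A)&\geq2\alpha+(h-1)\beta_l+(h-l)\beta_1+(l-1)\beta_h\\
&\geq2\alpha+(h-1)\beta_l+\min_i\beta_i\geq3\alpha,
\end{align*}
contrary to \eqref{eq: hyp}.

\subsection{The case $s\neq0$}
Here $\varphi$ lifts $A$ to the product of $\R$ and a finite group. In such a group we can follow \cite{Ruz91,LSm95}: reduce modulo the difference of two extreme points and apply Kneser's theorem.

\begin{lem}\label{lem: cylinder}
Let $H$ be a finite abelian group and let $\nu$ be the product of Lebesgue and counting measure on $\R\times H$. Let $X\subset\R\times H$ be a compact set of measure $\alpha>0$ such that $X-X$ generates the group and $\nu(X-X)<3\alpha$. Then the diameter $d$ of the projection of $X$ to $\R$ satisfies
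\[d\,|H|\leq\nu(X-X)-\alpha.\]
\end{lem}
\begin{proof}
After a translation, $X\subset[0,d]\times H$ contains $0$ and a point $\omega$ with first coordinate $d$. The quotient $\bar G=(\R\times H)/\Z\omega$ is compact, and its induced Haar measure, again denoted by $\nu$, has total mass $d|H|$. The image $\bar X$ of $X$ has measure $\alpha$.

The subsets $X$ and $X-\omega$ of $X-X$ meet in a null set and both map onto $\bar X$. So for every Borel set $S\subset\bar G$ containing $\bar X$, the part of $X-X$ lying over $S$ has measure at least
\begin{equation}\label{eq: fold}
\nu\big(S\cap(\bar X-\bar X)\big)+\alpha.
\end{equation}
Taking $S=\bar G$ we see that it suffices to prove $\bar X-\bar X=\bar G$, and also that $\nu(\bar X-\bar X)<2\alpha$. By Theorem \ref{thm: Kneser} the stabiliser $P$ of $\bar X-\bar X$ is open and
\[\nu(\bar X-\bar X)=2\nu(\bar X+P)-\nu(P).\]

Suppose $P\neq\bar G$. Since $\bar X$ contains $0$ and generates $\bar G$, it meets at least two cosets of $P$. Then $\bar X-\bar X$ has larger measure than $\bar X+P$, so it contains a coset $C$ disjoint from $\bar X$. Write $C=C_1-C_2$ with cosets $C_i$ meeting $\bar X$ and let $X_i$ be the part of $X$ over $C_i$. Clearly
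\[\nu(\bar X+P)-\nu(P)\geq\alpha-\nu(X_i)\qquad(i=1,2).\]
If $\omega_i\in X_i$ has maximal first coordinate, then $X_1-\omega_2$ and $\omega_1-X_2$ lie over $C$ and meet in a null set. Combining this with \eqref{eq: fold} for $S=\bar G\setminus C$ we obtain
\[\nu(X-X)\geq2\nu(\bar X+P)-2\nu(P)+\alpha+\nu(X_1)+\nu(X_2)\geq3\alpha,\]
a contradiction. Thus $P=\bar G$, and $\bar X-\bar X=\bar G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: circle}]
We may normalise $\varphi$ so that $s=1$ and $\kappa_1=0$. Let $H\subset\Q/\Z$ be generated by the classes of the $\kappa_i$, put $q=|H|$, and consider
\[\iota\colon A\to\R\times H,\qquad\iota(a)=(a+\kappa_i,\ \kappa_i\bmod1)\quad(a\in I_i).\]
This is a section over $A$ of the homomorphism $\pi\colon\R\times H\to\T$, $\pi(y,\kappa)=y-\kappa$, which preserves measure locally. Since $\varphi$ is a Freiman homomorphism, $a-b\in\T$ determines the first coordinate of $\iota(a)-\iota(b)$, and hence also the second. So $\pi$ maps $\iota(A)-\iota(A)$ bijectively onto $A-A$.

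The closure $X$ of $\iota(A)$ is a finite union of intervals with $\nu(X)=\alpha$ and $\nu(X-X)=\mu(A-A)$. By the choice of $H$ the set $X-X$ generates $\R\times H$. By Lemma \ref{lem: cylinder} the diameter $d$ of $\varphi(A)$ satisfies $qd\leq\mu(A-A)-\alpha$. As $qa\equiv q\varphi(a)$ modulo $1$, the claim follows.
\end{proof}

\section{Proof of Theorem A}
It remains to pass from simple subsets of the circle to arbitrary sets. As in \cite{Bil98,CdR19}, this works because only finitely many characters can occur. Indeed, if a character $\chi$ maps a measurable set $K$ into an arc of length $\ell'<1/2$, then
\begin{equation}\label{eq: Fourier}
|\widehat{1_K}(\chi)|\geq\mu(K)\cos(\pi\ell').
\end{equation}

\begin{lem}\label{lem: approximation}
Let $K\subset G$ be compact, $\Omega$ an open neighbourhood of $0$ and $\chi$ a character. There are a continuous surjective homomorphism $\pi\colon G\to\T^d$, through which $\chi$ factors, and a simple set $O\subset\T^d$ with $K\subset\pi^{-1}(O)\subset K+\Omega$.
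\end{lem}
\begin{proof}
Characters separate points, so $\Omega$ contains the preimage of a neighbourhood of $0$ under a homomorphism $\pi$ given by finitely many characters, among which we include $\chi$. The image of $\pi$ is a closed connected subgroup of a torus, hence a torus. Now cover $\pi(K)$ by finitely many small open boxes centred at points of $\pi(K)$.
\end{proof}

In this situation $\mu(O)\geq\mu(K)$. Moreover $\mu(O-O)\leq\mu(K-K+\Omega-\Omega)$, which is arbitrarily close to $\mu(K-K)$ for small $\Omega$.

Now let $A$ be as in Theorem A and put $\ell=\mu(A-A)-\alpha$, so that $\ell<\min\{2\alpha,1/2\}$.

\subsection{Simple subsets of a torus}
Assume that $A\subset\T^d$ is simple. Let $\iota_n\colon\T\to\T^d$ be given by $\iota_n(x)=(x,nx,\dots,n^{d-1}x)$. Each non-zero character of $\T^d$ is non-zero on the image of $\iota_n$ for large $n$, so these images equidistribute. The simple sets $A_n=\iota_n^{-1}(A)$ therefore satisfy $\mu(A_n)\to\alpha$ and $\limsup\mu(A_n-A_n)\leq\mu(A-A)$.

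For large $n$, Proposition \ref{prop: circle} yields a non-zero character $\chi_n$ of $\T$ mapping $A_n$ into a closed arc $I_n$ of length $\ell+o(1)$. By \eqref{eq: Fourier} we have $|\widehat{1_{A_n}}(\chi_n)|\geq c$ for a constant $c>0$. Choose a trigonometric polynomial $Q$ on $\T^d$ with $\|1_A-Q\|_1<c$. Since $|1_A-Q|$ is Riemann integrable, also $\|1_{A_n}-Q\circ\iota_n\|_1<c$ for large $n$. Hence $\chi_n=\chi\circ\iota_n$ for one of the finitely many frequencies $\chi$ of $Q$.

Along a subsequence $\chi$ is constant and the arcs $I_n$ converge to a closed arc $I$ of length $\ell$. Every point of the open set $A$ is a limit of points of $\iota_n(A_n)$, so $\chi(A)\subset I$. Clearly $\chi\neq0$.

\subsection{The general case}
Fix a compact set $K_0\subset A$ of positive measure. For a finite set $S\subset A$ and small $\eta>0$ let $\Sigma(S,\eta)$ be the set of non-zero characters of $G$ mapping $K_0\cup S$ into a closed arc of length $\ell+2\eta$. It is finite by \eqref{eq: Fourier} and Parseval's identity.

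To see that it is non-empty, choose a compact $K$ with $K_0\cup S\subset K\subset A$ and $\mu(K)>\alpha-\eta$. Lemma \ref{lem: approximation} gives $\pi$ and a simple set $O\supset\pi(K)$ with
\begin{equation}\label{eq: O}
\mu(O)>\alpha-\eta,\qquad\mu(O-O)<\mu(A-A)+\eta.
\end{equation}
For small $\eta$ the set $O$ satisfies \eqref{eq: hyp}, and the character found in the previous step, composed with $\pi$, lies in $\Sigma(S,\eta)$.

The finite non-empty sets $\Sigma(S,\eta)$ shrink as $S$ grows and $\eta$ decreases, so they have a common element $\chi$. By compactness of the space of closed arcs, $\chi(A)$ lies in a closed arc of length $\ell$.

\subsection{The long arc}
Suppose that some $g\notin A-A$ has $\|\chi(g)\|<\alpha$. Let $\eta>0$ be small, in particular $\|\chi(g)\|<\alpha-\eta$, and take a compact $K\subset A$ with $\mu(K)>\alpha-\eta$. Apply Lemma \ref{lem: approximation} to $K$ and $\chi$ and regard $\chi$ as a character of $\T^d$. If $\Omega$ is small enough, then \eqref{eq: O} holds, $\chi(O)$ lies in an arc of length $\ell+\eta$, and $g+\Omega$ is disjoint from $K-K+\Omega-\Omega$. As $\pi$ is open, $\pi(g)$ is then not in the closure of $O-O$.

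For primes $p\to\infty$ choose homomorphisms $\iota_p\colon\Z/p\to\T^d$ with equidistributing images, for example $x\mapsto\frac xp(1,n,\dots,n^{d-1})$ with $n=n(p)$ tending to infinity slowly. For large $p$ the character $\chi\circ\iota_p$ is non-zero, and after an automorphism of $\Z/p$ it is $x\mapsto x/p$.

The set $O_p=\iota_p^{-1}(O)$ lies in an interval of length $(\ell+\eta)p<p/2$, so we can treat it as a set of integers. For large $p$ we have $|O_p|>(\alpha-\eta)p$ and $|O_p-O_p|\leq3|O_p|-4$. Since $\ell+\eta<2(\alpha-\eta)$, the set $O_p$ contains two consecutive integers. By Theorem \ref{thm: integers} and the remark following it, $O_p-O_p$ contains every $x$ with $\|x/p\|<\alpha-\eta$.

Now choose $x_p\in\Z/p$ with $\iota_p(x_p)\to\pi(g)$. Then $\|x_p/p\|\to\|\chi(g)\|$, so $\iota_p(x_p)\in O-O$ for large $p$. This contradiction proves Theorem A. \qed

\begin{rem}\label{rem: sharp}
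Let $0<a<1/20$. The set $A=[0,a]\cup[\frac15,\frac15+a]\subset\T$ has $\mu(A-A)=3\mu(A)=6a$, and no non-zero dilate of it lies in an arc of length $4a$. So the first inequality in \eqref{eq: hyp} cannot be relaxed.

For $0\leq b<a/2$ the set $A=\{0\}\cup[b,a+b]\cup\{a+2b\}$ satisfies \eqref{eq: hyp} with $\mu(A-A)-\mu(A)=a+2b$, and no non-zero dilate of it lies in a shorter arc.
\end{rem}

\section{Difference sets modulo a large prime}
In this last section we prove Theorem B. We pass to a limit on a compact group, in the manner of \cite{Sze18}, while keeping track of individual elements.

It is enough to show that $A$ lies in a progression with at most $(p+1)/2$ terms, because then Theorem \ref{thm: integers} applies. Assume that this fails for a fixed $\epsilon$ and a sequence of sets $A_i\subset\Z/p_i$ with $p_i\to\infty$. By Theorem \ref{thm: sparse} we have $|A_i|>c_0p_i$.

List the characters $\xi_{i,1},\xi_{i,2},\dots$ of $\Z/p_i$ in order of decreasing $|\widehat{1_{A_i}}|$, putting $\xi_{i,j}=0$ for $j>p_i$. By Parseval's identity
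\begin{equation}\label{eq: decay}
|\widehat{1_{A_i}}(\xi_{i,j})|\leq j^{-1/2}\qquad(j\leq p_i).
\end{equation}
Let $\pi_i=(\xi_{i,j})_j\colon\Z/p_i\to\T^{\N}$ and let $\Lambda$ be the character group of $\T^{\N}$, with its standard basis $\xi_1,\xi_2,\dots$. As $\Lambda$ is countable, after passing to a subsequence each $\xi\circ\pi_i$ with $\xi\in\Lambda$ is either eventually zero or eventually non-zero. The characters of the first kind form a subgroup $\Lambda_0$, and $\Lambda/\Lambda_0$ is torsion-free because the primes $p_i$ tend to infinity. Thus the annihilator $G$ of $\Lambda_0$ is a compact connected metrisable group. The push-forwards of the uniform measures on $\Z/p_i$ converge weakly to its Haar measure $\mu$.

Along a further subsequence, the push-forwards of the uniform measure restricted to $A_i$ and to $A_i-A_i$ converge to $f\mu$ and $F\mu$. Here $f,F\colon G\to[0,1]$ are Borel functions and we may take $F$ to be even. With $\alpha=\int f>0$ our hypotheses give
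\begin{equation}\label{eq: limit}
\int F<\min\{3\alpha,\ \tfrac12+\alpha,\ 1\}.
\end{equation}
Let $L\subset G$ be the set of all limits of subsequences of sequences $\pi_i(a_i)$ with $a_i\in A_i$, and write $\tilde f(x)=f(-x)$.

\begin{lem}\label{lem: limit}
\begin{enumerate}
\item We have $F=1$ almost everywhere on $\{f*\tilde f>0\}$.
\item For each $a\in L$ we have $F(x-a)\geq f(x)$ for almost all $x$.
\end{enumerate}
\end{lem}
\begin{proof}
The second item is the limit of the inclusions $A_i-a_i\subset A_i-A_i$. For the first, let $C_i$ be the complement of $A_i-A_i$, a symmetric set. Then
\[\sum_{j\leq p_i}|\widehat{1_{A_i}}(\xi_{i,j})|^2\,\widehat{1_{C_i}}(\xi_{i,j})=0.\]
By \eqref{eq: decay} and Cauchy--Schwarz the terms with $j>J$ contribute at most $J^{-1/2}$. So we may pass to the limit and get
\[\sum_j|\hat f(\xi_j)|^2\,\widehat{(1-F)}(\xi_j)=0.\]
The $\xi_j$ restrict to distinct characters of $G$. If $\xi\in\Lambda$ restricts to none of these, then the position of $\xi\circ\pi_i$ in our list tends to infinity, so $\hat f(\xi)=0$ by \eqref{eq: decay}. By Parseval's identity the last equation thus says $\int(f*\tilde f)(1-F)=0$.
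\end{proof}

We now turn these data into a set to which Theorem A applies. Let $S=\{f>0\}$. For a basis of open neighbourhoods $\Omega_n$ of $0$ in $G$, the density of $S$ in $x+\Omega_n$ tends to $1_S(x)$ in $L^1$, and hence almost everywhere along a subsequence. Let $S^*$ be the set of points of $S$ where it tends to $1$ along this subsequence. For $x,y\in S^*$ the set of $u$ with $x+u\in S$ and $y+u\in S$ has positive measure. So $f*\tilde f>0$ on $S^*-S^*$.

For $0\leq b\leq1$ put $J(b)=\{s\in\T\mid\|s\|\leq b/2\}\cup\Q/\Z$, a dense symmetric set of measure $b$. Choose a countable dense subset $L_0\subset L$ and consider
\[A^\sharp=\{(x,s)\mid x\in S^*,\ s\in J(f(x))\}\cup(L_0\times\{0\})\subset G\times\T.\]
This set has measure $\alpha$. By Lemma \ref{lem: limit}, its difference set is contained in $\{(x,s)\mid s\in J(F(x))\}$ up to a null set, and so has inner measure at most $\int F$.

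By \eqref{eq: limit} and Theorem A, some non-zero character $(x,s)\mapsto\chi(x)+ns$ maps $A^\sharp$ into a closed arc $I$ of length less than $1/2$. The fibres of $A^\sharp$ over $S^*$ are dense in $\T$, which forces $n=0$. Hence $\chi\neq0$ and $\chi(L)\subset I$.

Extend $\chi$ to a character $\xi\in\Lambda\setminus\Lambda_0$ and let $I'\supset I$ be an open arc of length less than $1/2$. For large $i$ the character $\xi\circ\pi_i$ of $\Z/p_i$ is non-zero. It also maps $A_i$ into $I'$, since otherwise a limit point would give $a\in L$ with $\chi(a)\notin I'$. Therefore $A_i$ lies in a progression with at most $(p_i+1)/2$ terms. This contradiction proves Theorem B. \qed

\end{document}
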